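\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand\labelenumi{(\roman{enumi})}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\vep}{\varepsilon}
\newcommand{\se}{\mathbf{e}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}

\title{Sharp upper deviation probabilities for last-passage percolation with general weights}
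\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G(x)$ be the last-passage time from the origin to $x$ in $\Z^d$, $d\ge2$, with i.i.d.\ weights.
Its upper large deviations are understood precisely for a few exactly solvable planar models.
For general weights, superadditivity gives only a convex rate function.
Under an exponential moment assumption, we prove that this function is real-analytic with positive definite Hessian on the whole upper deviation region, and we obtain an asymptotic equivalent $Cn^{-d/2}\e^{-nI}$ for the deviation probability at distance~$n$.
We reduce the probability to a first moment, as do Chataignier and Luo for the maximum of a branching random walk, and we handle the recombination of lattice paths through an exact renewal representation.
As an application, we show that the geodesic conditioned on an upper deviation converges, under diffusive scaling, to a Brownian bridge.
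\end{abstract}

\tableofcontents

\section{Introduction}

Directed last-passage percolation asks on a lattice the question that the maximum of a branching random walk asks on a tree.
Fix $d\ge2$ and attach to the sites of $\Z^d$ independent weights $(\omega_u)$ with common law~$\nu$.
A \emph{path} has its steps in the canonical basis $\{\se_1,\dots,\se_d\}$, and its weight is the sum of the weights of its sites, the first site excluded.
For $u\le v$, let $G(u,v)$ be the largest weight of a path from $u$ to~$v$, and write $G(x)=G(0,x)$.
A path that attains the maximum is a \emph{geodesic}.
For $x\in\Z_+^d$, we call $|x|=x_1+\dots+x_d$ the \emph{level} of~$x$ and set $\bar x=(x_1,\dots,x_{d-1})$.

Let $\omega$ have law~$\nu$ and essential supremum $\omega_{\max}\le\infty$.
We assume throughout that
\begin{equation}\label{eq:A1}
\omega\text{ is not constant}\quad\text{and}\quad\E|\omega|<\infty,
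\end{equation}
and that, for some $\theta_\infty\in(0,\infty]$,
\begin{equation}\label{eq:A2}
\{\theta>0:\E[\e^{\theta\omega}]<\infty\}=(0,\theta_\infty).
\end{equation}
Bounded, Gaussian, Poisson, gamma and geometric weights are allowed.
After a change of sign, so is directed first-passage percolation with any non-constant, integrable, non-negative site weights.
We say that $\nu$ is \emph{lattice} if it is carried by an arithmetic progression.
In that case we apply an increasing affine map to the weights, so that they are integers with maximal span~$1$.

The \emph{shape function} $g(x)=\sup_k\E[G(kx)]/k$ is superadditive on $\Z_+^d$, and it extends to a concave homogeneous function on $(0,\infty)^d$ (see e.g.~\cite{Martin}).
Let $\Delta=\{\xi\in(0,1)^{d-1}:\sum\xi_i<1\}$, and abbreviate $g(\xi)=g(\xi,1-\sum\xi_i)$.
We study $\P(G(x)\ge tn)$, where $|x|=n$, $\bar x\approx n\xi$, and $(\xi,t)$ belongs to the \emph{upper deviation region}
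\[
\cR=\{(\xi,t):\xi\in\Delta,\ g(\xi)<t<\omega_{\max}\}.
\]

By a superadditivity argument that goes back to work on first-passage percolation~\cite{Kesten86}, this probability is $\e^{-nI(\xi,t)+o(n)}$ for a convex function~$I$; see~\cite{GS} for the version at positive temperature.
Finer results rely on integrability.
For $d=2$, Sepp\"al\"ainen~\cite{Sep} and Johansson~\cite{Joh} computed $I$ for exponential and geometric weights.
For exponential weights, Basu and Ganguly~\cite{BG} used random matrices to show that, conditionally on an upper deviation, the transversal exponent of the geodesic drops from $2/3$ to~$1/2$.
Baik, Cordaro, and Tripathi~\cite{BCT} studied the conditioned passage times in the same model.
In the continuum, Liu~\cite{Liu} and Liu and Wang~\cite{LW} obtained Gaussian limits from exact formulas.
These works led to the conjecture that the conditioned geodesic is asymptotically a Brownian bridge.
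Ganguly, Hegde, and Zhang~\cite{GHZ} proved it for the directed landscape and for the continuum polymer.

For general weights, three questions have, to our knowledge, remained open, even in the plane.
Is $I$ smooth and strictly convex?
What is the probability up to a factor $1+o(1)$?
Is the Brownian bridge limit universal?
We answer all three, in every dimension and on the whole of~$\cR$.
On a tree, the second question was answered by Luo~\cite{Luo} for large deviations and by Chataignier and Luo~\cite{CL} for moderate ones.

The letters $C$ and $c$ stand for positive finite constants whose value may change at each occurrence.
We write $a_n\sim b_n$ when $a_n/b_n\to1$.

\subsection{Main results}

Consider sites $x_n\in\Z_+^d$ and real numbers $t_n$, which are integers in the lattice case, such that
\begin{equation}\label{eq:seq}
|x_n|=n\quad\text{and}\quad y_n:=\frac{(\bar x_n,t_n)}{n}\xrightarrow[n\to\infty]{}y\in\cR.
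\end{equation}

\begin{theorem}\label{th:main}
Assume~\eqref{eq:A1} and~\eqref{eq:A2}.
There exist real-analytic functions $I,C^*\colon\cR\to(0,\infty)$ such that the Hessian $\nabla^2I$ is everywhere positive definite and, for all sequences satisfying~\eqref{eq:seq},
\[
\P(G(x_n)\ge t_n)\sim C^*(y)\,n^{-d/2}\,\e^{-nI(y_n)}.
\]
\end{theorem}

This is the counterpart for $G$ of the Bahadur--Rao theorem~\cite{BR}.
The constant $C^*$ is given in~\eqref{eq:constant}.
Since the sequences are arbitrary, the equivalent is uniform on compact subsets of~$\cR$.
Applying it to $t_n$ and to $t_n+u$ gives the law of the overshoot.

\begin{corollary}\label{cor:overshoot}
Under the same assumptions, for any $u\ge0$, integer in the lattice case,
\[
\P(G(x_n)\ge t_n+u\mid G(x_n)\ge t_n)\to\e^{-u\,\partial_tI(y)}.
\]
\end{corollary}

If $\nu$ has atoms, geodesics need not be unique.
We call \emph{canonical} the geodesic whose sequence of steps is lexicographically smallest.

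\begin{theorem}\label{th:bridge}
Assume~\eqref{eq:A1}, \eqref{eq:A2}, and~\eqref{eq:seq}.
Let $(\pi_k)_{k\le n}$ be the canonical geodesic from $0$ to~$x_n$.
Conditionally on $\{G(x_n)\ge t_n\}$, the following holds.
\begin{enumerate}
\item The $\R^d$-valued process
\[
W_n(s)=\frac{\big(\bar\pi_{\lfloor sn\rfloor},G(\pi_{\lfloor sn\rfloor})\big)-\lfloor sn\rfloor y_n}{\sqrt n},\qquad 0\le s\le1,
\]
converges in law in the Skorokhod space to a Brownian bridge with covariance matrix $(\nabla^2I(y))^{-1}$.
\item With probability tending to~$1$, every geodesic from $0$ to $x_n$ meets $\pi$ at least once in any $C\log n$ consecutive steps, where $C$ depends on $\nu$ and~$y$.
\end{enumerate}
\end{theorem}

\begin{remark}
No curvature or differentiability of $g$ is assumed.
On the other hand, our estimates are not uniform as $t\downarrow g(\xi)$, so they say nothing about moderate deviations or typical fluctuations.
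We do not treat undirected first-passage percolation.
\end{remark}

\subsection{Strategy of the proof}

The expected number of paths heavier than $t_n$ is far larger than $\P(G(x_n)\ge t_n)$, because such paths come in clusters.
On a tree, Chataignier and Luo~\cite{CL}, following Bramson, Ding, and Zeitouni~\cite{BDZ}, proceed as follows.
They replace the probability by the first moment of a count in which each cluster appears once.
The many-to-one formula turns this moment into an expectation over a single random walk, the spine.
A barrier on the spine confines the competition from other particles to a short time window, and a local limit theorem gives the equivalent.

We also reduce the probability to a first moment.
We count only the canonical geodesic, which gives a spine weighted by the probability that no detour improves on it.
We then look for times at which the past and the future of the spine lie on opposite sides of a linear barrier.
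At suitable such times, called \emph{cuts}, competition is weak.
The new difficulty is that lattice paths recombine, so that competition occurs all along the spine and changes even the exponential rate.
Three steps deal with it.

First, a usable barrier exists only if the tilted spine does linearly better than the best path in a typical environment.
We prove that this holds for every tilt associated with a point of~$\cR$.
Otherwise, typical and atypical stretches could be alternated at no exponential cost, and the freedom in placing them would contradict a polynomial upper bound.
Second, we prove that the distances between cuts have exponential tails.
Third, we remove the remaining interaction across cuts by keeping only a random subset of them.

The last two steps belong to the tradition of Ornstein--Zernike theory~\cite{CC,CIV,IV}.
The bound on the mass of irreducible bridges is Kesten's argument for self-avoiding walks~\cite{Kesten63}.
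Our inclusion--exclusion over cuts is of the type used in the lace expansion~\cite{BS}.
The idea of turning weakly dependent pieces into exactly independent ones by a further randomization appears in Ott and Velenik~\cite{OV}, with a different construction.

Section~\ref{sct:prelim} introduces the pressure and the many-to-one formula.
The three steps occupy Sections~\ref{sct:coexistence}, \ref{sct:gap}, and~\ref{sct:renewal}.
Section~\ref{sct:fourier} contains the local limit theorem.
Theorem~\ref{th:main} is proved in Section~\ref{sct:proof} and Theorem~\ref{th:bridge} in Section~\ref{sct:application}.

\section{Preliminaries}\label{sct:prelim}

\subsection{The pressure}

Let $\cP=\R^{d-1}\times(0,\theta_\infty)$ and $Y(x)=(\bar x,G(x))$.
For $p=(h,\theta)\in\cP$, define
\[
Z_n(p)=\sum_{|x|=n}\E\big[\e^{p\cdot Y(x)}\big].
\]
Splitting a geodesic at level $n$ gives $Z_{n+m}\le Z_nZ_m$.
Hence the \emph{pressure} $\psi(p)=\lim\frac1n\log Z_n(p)=\inf\frac1n\log Z_n(p)$ exists, and it is convex.
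Concatenating geodesics gives $\E[\e^{p\cdot Y(x)}]^k\le Z_{k|x|}(p)$.
Therefore
\begin{equation}\label{eq:apriori}
\E\big[\e^{p\cdot Y(x)}\big]\le\e^{|x|\psi(p)}\quad\text{and}\quad1\le Z_n(p)\e^{-n\psi(p)}\le(n+1)^d.
\end{equation}
With $h^*=\max_i h\cdot\bar\se_i$, we also have
\begin{equation}\label{eq:psibounds}
\theta\E[\omega]+h^*\le\log\E[\e^{\theta\omega}]+h^*\le\psi(p)\le\theta\omega_{\max}+h^*.
\end{equation}
As $\psi\le\log Z_1$, the function $\psi$ is finite, hence continuous, on~$\cP$.
We define
\begin{equation}\label{eq:I}
I(y)=\sup_{p\in\cP}\{p\cdot y-\psi(p)\}.
\end{equation}

\begin{lemma}\label{lem:attained}
For $y\in\cR$, we have $I(y)>0$, and the supremum in~\eqref{eq:I} is attained.
\end{lemma}

The proof is routine and is given in Appendix~\ref{sct:appendix}.
By~\eqref{eq:apriori} and Jensen's inequality, $\psi(sp)\le s\psi(p)$ for $s\in(0,1)$.
We say that $p$ is \emph{localized} if this inequality is strict for some $s\in(0,1)$.

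\subsection{A many-to-one formula for geodesics}

A \emph{word} $\gamma$ of length $|\gamma|=n\ge0$ is a sequence of $n$ pairs (step, weight) in $\{\se_1,\dots,\se_d\}\times\R$.
It describes a path $0=\gamma_0,\dots,\gamma_n$ carrying weights $w_1,\dots,w_n$.
We set $Y(\gamma)=(\bar\gamma_n,w_1+\dots+w_n)$.
We write $\gamma[i,j]$ for the word formed by the pairs $i+1,\dots,j$, and $\gamma\gamma'$ for concatenation.
On words of length~$n$, let $\mathrm{d}\gamma$ be the $n$-fold product of (counting measure)${}\otimes\nu$.

Given~$\gamma$, put the weight $w_k$ at $\gamma_k$ for each $k\ge1$, and independent weights with law~$\nu$ elsewhere.
We call the latter \emph{outer weights}.
For $j\ge i+2$, a \emph{bypass on $(i,j)$} is a path from $\gamma_i$ to $\gamma_j$ that has no other site in common with~$\gamma$.
It has length $j-i$, and it \emph{straddles} the times $k$ with $i<k<j$.
It \emph{wins} if it is heavier than $\gamma[i,j]$, or equally heavy and lexicographically smaller.
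Set
\[
q(\gamma)=\P(\text{no bypass wins}).
\]
The event that some bypass on $(i,j)$ wins is increasing in the outer weights, and it depends only on those at levels strictly between $i$ and~$j$.
We will often combine this with Harris' inequality~\cite{Harris}: under a product measure, two decreasing events are positively correlated.

\begin{lemma}[Many-to-one formula]\label{lem:many}
Let $\pi^x$ be the canonical geodesic from $0$ to~$x$, seen as a word.
For any measurable $F\ge0$,
\[
\sum_{x\in\Z_+^d}\E[F(\pi^x)]=\int F(\gamma)q(\gamma)\dd\gamma.
\]
Moreover, $q(\gamma\gamma')\le q(\gamma)q(\gamma')$.
\end{lemma}

\begin{proof}
Any path with the same endpoints as $\gamma$ differs from $\gamma$ by a sequence of bypasses.
Thus $\gamma$ is the canonical geodesic if and only if no bypass wins.
The formula follows by summing over paths and conditioning on their weights.
For the inequality, ignore the bypasses that straddle the junction, and use the independence of distinct levels.
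\end{proof}

For $p\in\cP$, define a measure on words by
\[
\mu_p(\mathrm{d}\gamma)=\e^{p\cdot Y(\gamma)-|\gamma|\psi(p)}q(\gamma)\dd\gamma.
\]
By~\eqref{eq:apriori} and Lemma~\ref{lem:many}, for sets of words $\mathcal A$ and $\mathcal A'$,
\begin{equation}\label{eq:mass}
1\le\mu_p(|\gamma|=n)\le(n+1)^d\quad\text{and}\quad\mu_p(\mathcal A\mathcal A')\le\mu_p(\mathcal A)\mu_p(\mathcal A').
\end{equation}

\section{Absence of phase coexistence}\label{sct:coexistence}

The purpose of this section is to show that only localized parameters matter.

\begin{proposition}\label{prop:localized}
If $I(y)>0$ and $p\in\cP$ attains the supremum in~\eqref{eq:I}, then $p$ is localized.
\end{proposition}

\begin{proof}
Suppose that it is not.
Write $I=I(y)$ and
\[
H(u,v)=\theta G(u,v)+h\cdot(\bar v-\bar u)-\psi(p)|v-u|.
\]
This quantity is superadditive.
Since $\psi(sp)=s\psi(p)$ for $s\in(0,1)$, the bounds~\eqref{eq:apriori} give
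\begin{equation}\label{eq:H}
\E[\e^{H(u,v)}]\le1\quad\text{and}\quad\sum_{|x|=n}\E[\e^{sH(0,x)}]\ge1\quad(0<s<1,\ n\ge0).
\end{equation}

\emph{Step 1: atypical stretches are cheap.}
We claim that, for any $\vep>0$ and all large~$\ell$, there exists $v$ with $|v|=\ell$ and
\begin{equation}\label{eq:cheap}
\E\big[\e^{H(0,v)};H(0,v)\ge I\ell/2\big]\ge\e^{-\vep\ell}.
\end{equation}
Fix $s_1>1$ with $s_1p\in\cP$, and let $s=1+\alpha(s_1-1)$ with $\alpha\in(0,1)$.
By~\eqref{eq:I},
\[
\psi(sp)\ge sp\cdot y-I=s\psi(p)+(s-1)I.
\]
Hence some $v$ of level $\ell$ satisfies $\E[\e^{sH}]\ge(\ell+1)^{-d}\e^{(s-1)I\ell}$, where $H=H(0,v)$.
By~\eqref{eq:H}, the event $\{H<I\ell/2\}$ contributes at most $\e^{(s-1)I\ell/2}$ to this expectation.
So, for large~$\ell$, H\"older's inequality yields
\[
1\le\E[\e^{sH};H\ge I\ell/2]\le\E[\e^{H};H\ge I\ell/2]^{1-\alpha}\,\E[\e^{s_1H}]^{\alpha}.
\]
As $\E[\e^{s_1H}]\le\e^{C\ell}$ by~\eqref{eq:apriori}, the claim follows by taking $\alpha$ small.

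\emph{Step 2: they can be placed in too many ways.}
Let $K=d+3$, and now define $s\in(0,1)$ by $(1-s)/s=1/(dK)$.
Take $\vep$ small, $\ell$ large, $v$ as in~\eqref{eq:cheap}, and $N=\lceil\e^{K\vep\ell}\rceil$.
Let $U=\{u\in\Z_+^d:|u|\le K(N+\ell)\}$, so that $\#U\le(2KN)^d$.
Call $u\in U$ \emph{heavy} if $H(u,u+v)\ge I\ell/2$.
By~\eqref{eq:H}, this has probability at most $\e^{-I\ell/2}$.

Consider the tuples $\mathbf z=(z_1,\dots,z_K)$ of sites of $\Z_+^d$ with $|z_i|<N$.
There are at most $N^{dK}$ of them.
For each one, set
\[
u_i=z_1+\dots+z_i+(i-1)v\quad\text{and}\quad V_{\mathbf z}=\sum_{i=1}^KH(u_i-z_i,u_i).
\]
Let $\cG_{\mathbf z}$ be the event that every heavy site is within sup-distance $\ell$ of some~$u_i$.
By H\"older's inequality and~\eqref{eq:H}, if $\vep$ is small enough and $\ell$ large enough,
\[
\E[\e^{sV_{\mathbf z}};\cG_{\mathbf z}^c]\le\big((2KN)^d\e^{-I\ell/2}\big)^{1-s}\le N^{-dK}.
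\]
On the other hand, $\sum_{\mathbf z}\E[\e^{sV_{\mathbf z}}]\ge N^K$ by~\eqref{eq:H} and independence.
Using H\"older's inequality again,
\[
N^K-1\le\sum_{\mathbf z}\E[\e^{sV_{\mathbf z}};\cG_{\mathbf z}]\le N^{dK(1-s)}\Big(\sum_{\mathbf z}\E[\e^{V_{\mathbf z}};\cG_{\mathbf z}]\Big)^s,
\]
so that $\sum_{\mathbf z}\E[\e^{V_{\mathbf z}};\cG_{\mathbf z}]\ge N^{K-1}/2$.
The variables $H(u_i,u_i+v)$ are independent of each other and of $(V_{\mathbf z},\cG_{\mathbf z})$, because they involve disjoint sets of sites.
By superadditivity and~\eqref{eq:cheap},
\begin{equation}\label{eq:toomany}
\sum_{\mathbf z}\E\big[\e^{H(0,u_K+v)};\ \cG_{\mathbf z},\ u_1,\dots,u_K\text{ are heavy}\big]\ge\tfrac12N^{K-1}\e^{-K\vep\ell}\ge\tfrac12N^{d+1}.
\end{equation}

If the event in~\eqref{eq:toomany} occurs for one tuple, there are at most $K(2\ell+1)^d$ heavy sites.
Since $(u_i)$ determines~$\mathbf z$, the event then occurs for at most $(K(2\ell+1)^d)^K$ tuples.
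The left-hand side of~\eqref{eq:toomany} is therefore at most
\[
C\ell^{dK}\sum_{x\in U}\E[\e^{H(0,x)}]\le C\ell^{dK}N^d.
\]
As $N$ grows exponentially in~$\ell$, this is a contradiction.
\end{proof}

\section{Non-contributing words}\label{sct:gap}

In Sections~\ref{sct:gap}--\ref{sct:fourier}, we fix a localized $p=(h,\theta)$ and write $\mu=\mu_p$.
Choose $s\in(0,1)$ and $a\in\R$ such that
\begin{equation}\label{eq:a}
\psi(sp)/s<a<\psi(p).
\end{equation}
To a word $\gamma$ of length $n$ we associate the walk
\[
S_k=p\cdot Y(\gamma[0,k])-ak,\qquad0\le k\le n.
\]
Let $b=(a-h^*)/\theta$.
By~\eqref{eq:psibounds}, $\E[\omega]<b<\omega_{\max}$.
Fix $b'\in(b,\omega_{\max})$, so that $\P(\omega<b)>0$ and $\P(\omega\ge b')>0$.
Let $\se$ be a step with $h\cdot\bar\se=h^*$, and let $\se'$ be another step.
Then
\begin{equation}\label{eq:increment}
\theta(w_k-b)-2|h|\le S_k-S_{k-1}\le\theta(w_k-b),
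\end{equation}
where $|h|$ is the Euclidean norm. There is equality on the right when the $k$th step is~$\se$.

A word is \emph{descending} if $S_n\le0$.
It is a \emph{bridge} if $0<S_k\le S_n$ for $1\le k\le n$.
The empty word is both.
Let $r$ be a large integer.
A time $k\in[r+1,n-r]$ is a \emph{cut} of $\gamma$ if
\[
S_i\le S_k<S_j\quad\text{for all }i\le k<j,
\]
and if the steps numbered $k-r,\dots,k+r$ form the pattern $\se'\se^{2r}$, that is, one step $\se'$ followed by $2r$ steps~$\se$.
Let $\cN$ be the set of words without cut.
A word of $\cN$ is
\begin{itemize}
\item an \emph{initial piece} if $S_k\le S_n$ for all $k$ and its steps end with $\se'\se^r$;
\item a \emph{final piece} if $S_k>0$ for all $k\ge1$ and its steps begin with $\se^r$;
\item a \emph{middle piece} if it is both.
\end{itemize}
Two occurrences of $\se'\se^{2r}$ cannot overlap.
It follows that splitting at the cuts is a bijection from the words having a cut onto the sequences made of an initial piece, any number of middle pieces, and a final piece.
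In particular, a bridge that begins with $\se^r$ and ends with $\se'\se^r$ is, in a unique way, a concatenation of middle pieces.

The next proposition says that long words without cut do not contribute.

\begin{proposition}\label{prop:gap}
For $r$ large enough, the middle pieces have total $\mu$-mass at most $5/4$, and there exists $\delta>0$ such that
\[
\int_{\cN}\e^{\delta(|\gamma|+|Y(\gamma)|)}\mu(\mathrm{d}\gamma)<\infty.
\]
\end{proposition}

We need two lemmas, in which the constants do not depend on~$r$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item The descending words of length $n$ have $\mu$-mass at most $C\e^{-cn}$.
\item If a word satisfies $S_{j-1}\ge S_i$, then the probability that some bypass on $(i,j)$ is at least as heavy as $\gamma[i,j]$ is at most $C\e^{-c(j-i)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:many}, the mass in (i) is
\[
\sum_{|x|=n}\E\big[\e^{p\cdot Y(x)-n\psi(p)};p\cdot Y(x)\le an\big]\le(n+1)^d\e^{-n(\psi(p)-a)}.
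\]
For (ii), remove the last step of the bypass and let $m=j-i-1$.
We obtain a path of length $m$ from $\gamma_i$ that collects only outer weights and is at least as heavy as $\gamma[i,j-1]$.
It ends within distance $2$ of $\gamma_{j-1}$.
By Markov's inequality and~\eqref{eq:apriori}, the probability is at most
\[
\sum_{|x|=m}\P(p\cdot Y(x)\ge am-2|h|)\le C(m+1)^d\e^{-m(sa-\psi(sp))}.
\]
In both cases we conclude by~\eqref{eq:a}.
\end{proof}

\begin{lemma}\label{lem:glue}
There exists $c_0>0$ such that $q(\gamma\gamma')\ge c_0q(\gamma)q(\gamma')$ for all bridges $\gamma$ and~$\gamma'$.
If the junction is a cut of $\gamma\gamma'$, then $c_0$ can be replaced by $1-C\e^{-cr}$.
\end{lemma}

\begin{proof}
Let $k=|\gamma|$.
By Harris' inequality,
\[
q(\gamma\gamma')\ge q(\gamma)q(\gamma')\,\P(\text{no bypass straddling $k$ wins}).
\]
For $i<k<j$ we have $S_i\le S_k\le S_{j-1}$.
By Lemma~\ref{lem:basic}(ii), the probability that a bypass of length greater than $L$ straddles $k$ and wins is at most $C\e^{-cL}$.

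If $k$ is a cut, no bypass of length at most $r$ straddles it.
Indeed, both endpoints would lie on a segment in direction~$\se$, and only one path joins two such sites.
This proves the second claim.

In general, choose $L$ with $C\e^{-cL}\le1/2$.
By~\eqref{eq:increment}, the average of $w_{i+1},\dots,w_{j-1}$ is at least~$b$.
So no straddling bypass of length at most $L$ wins if all outer weights within distance $L$ of the junction are less than~$b$.
This event is decreasing and its probability is bounded below.
Another application of Harris' inequality concludes.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
\emph{Step 1: middle pieces.}
Take $r$ such that the second constant in Lemma~\ref{lem:glue} is at least $4/5$.
Let $f_L$ be the mass of the middle pieces of length at most~$L$.
Distinct sequences of middle pieces give distinct words.
Hence, by~\eqref{eq:mass},
\[
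(4f_L/5)^k\le\mu(|\gamma|\le kL)\le(kL+1)^{d+1}.
\]
Letting $k\to\infty$ and then $L\to\infty$, we see that the total mass $f$ of middle pieces is at most $5/4$.

\emph{Step 2: bridges without cut.}
Let $\cB$ be the set of bridges in~$\cN$.
Let $\mathcal A$ and $\mathcal A'$ be the sets of words with all weights at least $b'$, and with steps $\se^r$ and $\se^r\se'\se^r$ respectively.
For $r$ large, these words are bridges, by~\eqref{eq:increment}.
Both sets have positive mass, because no bypass wins when the relevant outer weights are all less than~$b$.

A word of $\mathcal A\cB\mathcal A'$ is a concatenation of middle pieces.
It has at most one cut, since the pattern of a cut must start at the last step $\se'$ of the factor in~$\cB$.
By Lemma~\ref{lem:glue} and~\eqref{eq:mass},
\[
c_0^2\mu(\mathcal A)\mu(\cB)\mu(\mathcal A')\le f+f^2.
\]
Thus $\mu(\cB)<\infty$.

\emph{Step 3: $\cN$ has finite mass.}
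Let $\cD$ be the set of words covered by a descending prefix and a descending suffix.
In other words, $\gamma\in\cD$ if $S_j\le S_0$ and $S_n\le S_{j'}$ for some $j'\le j$.
One of these two factors has length at least $n/2$.
By Lemma~\ref{lem:basic}(i) and~\eqref{eq:mass}, there exists $\kappa>0$ such that
\begin{equation}\label{eq:D}
\mu(\gamma\in\cD,|\gamma|=n)\le C\e^{-2\kappa n}.
\end{equation}
We claim that $\cN\subset\cD\cB\cD$, which implies $\mu(\cN)<\infty$.

Let $\gamma\in\cN$, and let $m$ be the last time at which $S$ is minimal.
If $m=n$, then $\gamma\in\cD$.
Otherwise, let $m'$ be the last time at which $S$ is maximal on $[m,n]$.
Then $\gamma[m,m']$ is a bridge.
List its endpoints and its cuts as $m=k_0<\dots<k_l=m'$.
Let $k$ be the last of $k_0,\dots,k_{l-1}$ such that $k=m$ or $S_k<\max_{j\le m}S_j$, and let $k'$ be the next time in the list.
Then $\gamma[k,k']\in\cB$.

The word $\gamma[0,k]$ is in~$\cD$, because $S_m\le S_0$ and $S_k\le S_j$ for some $j\le m$.
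Next, there exists $j\ge m'$ with $S_j\le S_{k'}$.
This is clear if $k'=m'$, and otherwise it holds because $k'$ is not a cut of~$\gamma$.
Since $S_n\le S_{m'}$, the word $\gamma[k',n]$ is in~$\cD$.
This proves the claim.

\emph{Step 4: exponential decay.}
Let $\gamma\in\cN$ have length~$n$, and let $m\le n$.
We claim that there exist $k\le m\le k'$ with
\begin{equation}\label{eq:split}
\gamma[0,k]\in\cN,\qquad\gamma[k,k']\in\cD,\qquad\gamma[k',n]\in\cN.
\end{equation}
If neither $\gamma[0,m]$ nor $\gamma[m,n]$ has a cut, take $k=k'=m$.

Suppose that $\gamma[0,m]$ has a cut, and let $k$ be the first one.
It is not a cut of~$\gamma$, so $S_j\le S_k$ for some $j>m$.
If $\gamma[j,n]$ has no cut, take $k'=j$.
Otherwise let $k'$ be its last cut.
Again this is not a cut of~$\gamma$, so $S_{j'}>S_{k'}$ for some $j'<j$.
We may take $j'\ge k$, because $S_k=\max_{i\le k}S_i$.
Then~\eqref{eq:split} holds.

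The remaining case is symmetric.
Take for $k'$ the last cut of $\gamma[m,n]$, find $j<m$ with $S_j>S_{k'}$, and take for $k$ the first cut of $\gamma[0,j]$, or $k=j$ if there is none.

Let $N_n=\mu(\gamma\in\cN,|\gamma|=n)$ and $B_n=\sum_{i\le n}N_{n-i}\e^{-\kappa i}$.
By~\eqref{eq:split} and~\eqref{eq:D},
\[
N_{n+m}\le CB_n\sum_{j\le m}N_{m-j}\e^{-2\kappa j}.
\]
Since $N_0=1$, we have $\e^{-\kappa m}\le B_m$, and therefore
\[
B_{n+m}=\sum_{l<m}N_{n+m-l}\e^{-\kappa l}+\e^{-\kappa m}B_n\le CB_nB_m.
\]
By Step 3, $B_n\to0$.
Choosing $m$ with $CB_m<1$ shows that $B_n$, and hence $N_n$, decays exponentially.

Finally, by the Cauchy--Schwarz inequality,
\[
\int_{\gamma\in\cN,\,|\gamma|=n}\e^{\pm\delta(w_1+\dots+w_n)}\mu(\mathrm{d}\gamma)\le N_n^{1/2}\big(Z_n(h,\theta\pm2\delta)\e^{-n\psi(p)}\big)^{1/2}.
\]
By~\eqref{eq:apriori} and the continuity of~$\psi$, this decays exponentially, uniformly for small~$\delta$.
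As $|\bar\gamma_n|\le n$, the proof is complete.
\end{proof}

\section{An exact renewal representation}\label{sct:renewal}

We denote by $*$ the convolution of measures on words induced by concatenation.
Let $\Lambda=2\pi\Z^d$ in the lattice case, and $\Lambda=2\pi\Z^{d-1}\times\{0\}$ otherwise.

\begin{proposition}\label{prop:renewal}
There exist a finite measure $\rho_0$ on words, non-zero finite measures $\rho_{\mathrm L}$ and $\rho_{\mathrm R}$, and a probability measure $\rho$ on non-empty words, such that
\begin{equation}\label{eq:renewal}
\mu=\rho_0+\sum_{j\ge0}\rho_{\mathrm L}*\rho^{*j}*\rho_{\mathrm R}.
\end{equation}
These four measures are non-negative and integrate $\e^{\delta(|\gamma|+|Y(\gamma)|)}$ for some $\delta>0$.
Moreover, if $|z|=1$, $k\in\R^d$, and $z^{|\gamma|}\e^{\ii k\cdot Y(\gamma)}=1$ for $\rho$-almost every~$\gamma$, then $z=1$ and $k\in\Lambda$.
\end{proposition}

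The pieces interact through the bypasses that straddle cuts.
The following lemma shows that this interaction is weak.

\begin{lemma}\label{lem:straddle}
For $r$ large enough and any word with exactly $l\ge1$ cuts, the probability that every cut is straddled by a winning bypass is at most $40^{-l}$.
\end{lemma}

\begin{proof}
On this event, take a minimal family of open intervals $(i,j)$ that carry winning bypasses and cover the cuts, and order it from left to right.
The intervals of odd rank are pairwise disjoint, and so are those of even rank.
One of these two subfamilies covers at least $l/2$ cuts.

Cuts are more than $2r$ apart, and a bypass straddling a cut has length greater than~$r$.
So a bypass straddling $m\ge1$ cuts has length at least~$rm$.
Fix a run of $m$ consecutive cuts.
By Lemma~\ref{lem:basic}(ii), the probabilities of a winning bypass, summed over the intervals that contain exactly these cuts, add up to at most
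\[
\sum_{L\ge rm}CL\e^{-cL}\le\eta^m,
\]
where $\eta=\eta(r)\to0$ as $r\to\infty$.
Events attached to disjoint intervals are independent, and there are at most $3^l$ families of disjoint runs.
The probability is therefore at most $3^l\eta^{l/2}$ once $\eta\le1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:renewal}]
Fix $r$ large enough for Proposition~\ref{prop:gap} and Lemma~\ref{lem:straddle}.

\emph{Step 1: inclusion--exclusion.}
Split a word at its cuts into pieces $\beta_0,\dots,\beta_l$, where $l\ge0$.
We may assume that $q(\beta_m)>0$ for all~$m$.
For $i\le j$, set
\[
Q([i,j])=\frac{q(\beta_i\cdots\beta_j)}{q(\beta_i)\cdots q(\beta_j)}.
\]
A subset $A$ of the $j-i$ junctions of $\beta_i\cdots\beta_j$ divides $[i,j]$ into $\#A+1$ intervals of indices.
We write $\prod_{J}$ for the product over these intervals.
Define $\Pi$ by either of the following relations, which are equivalent by M\"obius inversion:
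\begin{equation}\label{eq:mobius}
\Pi([i,j])=\sum_A(-1)^{\#A}\prod_JQ(J),\qquad Q([i,j])=\sum_A\prod_J\Pi(J).
\end{equation}
In particular, $\Pi([i,i])=1$.

Let $\tilde\P$ be the law of the outer weights of $\beta_i\cdots\beta_j$, conditioned on the decreasing event that no bypass within a single piece wins.
By the independence of distinct levels,
\[
\prod_JQ(J)=\tilde\P(\text{every winning bypass straddles a junction of }A).
\]
If some junction is straddled by no winning bypass, the alternating sum over $A$ of the corresponding indicators vanishes.
Otherwise it is at most $2^{j-i}$ in absolute value.
Harris' inequality and Lemma~\ref{lem:straddle} thus give
\begin{equation}\label{eq:Pi}
|\Pi([i,j])|\le20^{-(j-i)}.
\end{equation}

\emph{Step 2: restoring positivity.}
Define $T([i,j])=\sum_A2^{-\#A}\prod_J\Pi(J)$.
Writing $1=\frac12+\frac12$ at each junction of $A$ in the second relation of~\eqref{eq:mobius}, we obtain
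\begin{equation}\label{eq:QT}
Q([i,j])=\sum_A2^{-\#A}\prod_JT(J).
\end{equation}
We claim that $T_j:=T([i,j])$ satisfies $T_j/T_{j-1}\in[1/4,3/4]$ for $j>i$.
Indeed, $T_i=1$ and
\[
T_j=\Pi([i,j])+\frac12\sum_{m=i}^{j-1}T_m\Pi([m+1,j]).
\]
If the claim holds up to $j-1$, then $0<T_m\le4^{j-1-m}T_{j-1}$ for $i\le m<j$.
By~\eqref{eq:Pi},
\[
\Big|T_j-\frac12T_{j-1}\Big|\le T_{j-1}\sum_{m\ge1}\Big(\frac4{20}\Big)^m=\frac14T_{j-1}.
\]
This proves the claim, and hence
\begin{equation}\label{eq:T}
0<T([i,j])\le(3/4)^{j-i}.
\end{equation}

\emph{Step 3: the measures.}
The number $T([i,j])$ depends only on the word $\beta_i\cdots\beta_j$.
Consider the measure
\[
T([i,j])\,\mu(\mathrm{d}\beta_i)\cdots\mu(\mathrm{d}\beta_j)
\]
on words decomposed at their cuts, and call it~$\rho_0$.
Let $2\rho$ be its restriction to non-empty concatenations of middle pieces.
Let $2\rho_{\mathrm L}$ be its restriction to words made of an initial piece followed by any number of middle pieces.
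Let $\rho_{\mathrm R}$ be its restriction to words made of any number of middle pieces followed by a final piece.
Then~\eqref{eq:QT} is exactly~\eqref{eq:renewal}.

By Proposition~\ref{prop:gap} and dominated convergence, the integral of $\e^{\delta(|\gamma|+|Y(\gamma)|)}$ over the middle pieces is less than $4/3$ for small~$\delta$.
Together with~\eqref{eq:T} and Proposition~\ref{prop:gap}, this gives the exponential moments.

By~\eqref{eq:mass}, $\mu$ has infinite mass.
So $\rho_{\mathrm L}$ and $\rho_{\mathrm R}$ are non-zero, and $\rho$ has mass at least~$1$.
If this mass exceeded~$1$, then $\mu(|\gamma|\le n)$ would grow exponentially, contrary to~\eqref{eq:mass}.

\emph{Step 4: aperiodicity.}
We have $\rho=\mu/2$ on middle pieces.
So the identity $z^{|\gamma|}\e^{\ii k\cdot Y(\gamma)}=1$ holds for $\mu$-almost every bridge that begins with $\se^r$ and ends with $\se'\se^r$.

Fix $M>0$.
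Consider the words with steps $\se^{2m}\se'\se^r$ such that $w_m\ge-M$ and all other weights are at least~$b'$.
For $m$ large, they are bridges of this kind.
They also satisfy $q>0$.
Indeed, a bypass that avoids $\gamma_m$ also avoids $\gamma_{m+1},\dots,\gamma_{2m}$, so no bypass wins if the relevant outer weights are less than $b$ and $m(b'-b)>M+b$.
By Fubini's theorem, $w\mapsto\e^{\ii k_dw}$ is $\nu$-almost surely constant on $[-M,\infty)$.
As $M$ is arbitrary, $k_d=0$ in the non-lattice case and $k_d\in2\pi\Z$ in the lattice case.

The weights now play no role in the identity.
Compare words with steps $\se^{2m}\se'\se^r$ and $\se^m\se_j\se^m\se'\se^r$, all weights being at least~$b'$.
For $j=d$ this gives $z=1$, and for $j<d$ it then gives $k_j\in2\pi\Z$.
\end{proof}

\section{Asymptotics of the first moment}\label{sct:fourier}

\begin{proposition}\label{prop:analytic}
The function $\psi$ extends analytically to a complex neighborhood of~$p$.
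Uniformly for $p'$ in this neighborhood,
\begin{equation}\label{eq:Zn}
Z_n(p')=A(p')\e^{n\psi(p')}\big(1+O(\e^{-cn})\big),
\end{equation}
where $A$ is analytic and $A(p)>0$.
The matrix $\Sigma=\nabla^2\psi(p)$ is positive definite.
\end{proposition}

\begin{proof}
Write $\hat\rho(z,u)=\int z^{|\gamma|}\e^{u\cdot Y(\gamma)}\rho(\mathrm{d}\gamma)$, and likewise for the other three measures.
These functions are analytic for $|z|<\e^\delta$ and $|\operatorname{Re}u|<\delta$.
By~\eqref{eq:renewal}, for small~$z$,
\begin{equation}\label{eq:gf}
\sum_{n\ge0}z^n\e^{-n\psi(p)}Z_n(p+u)=\hat\rho_0(z,u)+\frac{\hat\rho_{\mathrm L}(z,u)\hat\rho_{\mathrm R}(z,u)}{1-\hat\rho(z,u)}.
\end{equation}
By Proposition~\ref{prop:renewal}, the only zero of $1-\hat\rho(\cdot,0)$ in the closed unit disc is $z=1$, and it is simple.
By Rouch\'e's theorem and the implicit function theorem, there exists $R>1$ such that, for small~$u$, the function $1-\hat\rho(\cdot,u)$ has exactly one zero $z(u)$ in $\{|z|\le R\}$.
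This zero is analytic in~$u$.
The residue theorem gives~\eqref{eq:Zn}, with $\psi(p+u)=\psi(p)-\log z(u)$ and
\[
A(p)=\frac{\hat\rho_{\mathrm L}(1,0)\hat\rho_{\mathrm R}(1,0)}{\int|\gamma|\dd\rho}>0.
\]
For real~$u$, this expression for $\psi$ agrees with the original definition, because of~\eqref{eq:Zn}.

The equation $\hat\rho(z(u),u)=1$ reads
\begin{equation}\label{eq:tilt}
\int\e^{u\cdot Y(\gamma)-(\psi(p+u)-\psi(p))|\gamma|}\rho(\mathrm{d}\gamma)=1.
\end{equation}
Differentiating twice shows that $Y(\gamma)-|\gamma|\nabla\psi(p)$ is centered under~$\rho$, with covariance $\Sigma\int|\gamma|\dd\rho$.
If $\Sigma k=0$, then $k\cdot Y(\gamma)$ is almost surely a fixed multiple of $|\gamma|$.
By Proposition~\ref{prop:renewal}, every real multiple of $k$ is then in~$\Lambda$, so $k=0$.
\end{proof}

For real $p'=p+u$ close to~$p$, multiply the four measures in~\eqref{eq:renewal} by the integrand of~\eqref{eq:tilt}.
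This gives a representation of $\mu_{p'}$ of the same form, with uniform exponential moments.
We mark the tilted measures with a prime.

Let $\mathfrak n$ be the centered Gaussian density on $\R^d$ with covariance~$\Sigma$.
Set $\zeta(\theta)=1/(1-\e^{-\theta})$ in the lattice case and $\zeta(\theta)=1/\theta$ otherwise.
For $(\bar x,w)\in\Z^{d-1}\times\R$, let
\[
F_\theta(\bar x,w)=\ind_{\{\bar x=0,\ w\ge0\}}\e^{-\theta w}.
\]

\begin{proposition}\label{prop:llt}
As $m\to\infty$ and $p'=(h',\theta')\to p$,
\[
m^{d/2}\int_{|\gamma|=m}F_{\theta'}(Y(\gamma)-v)\,\mu_{p'}(\mathrm{d}\gamma)=A(p)\zeta(\theta)\,\mathfrak n\Big(\frac{v-m\nabla\psi(p')}{\sqrt m}\Big)+o(1),
\]
uniformly in $v\in\Z^{d-1}\times\R$, or in $v\in\Z^d$ in the lattice case.
The same holds with $\mu_{p'}$ replaced by $\sum_j(\rho')^{*j}*\rho'_{\mathrm R}$ or by $\sum_j\rho'_{\mathrm L}*(\rho')^{*j}$, and $A(p)$ replaced by another positive constant.
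\end{proposition}

\begin{proof}
We follow the usual Fourier proof of the local limit theorem~\cite{Stone}.
On words of length~$m$, the Fourier transform of $Y$ under $\mu_{p'}$ is
\[
\Phi_m(k)=Z_m(p'+\ii k)\e^{-m\psi(p')}.
\]
By Proposition~\ref{prop:analytic}, $|\Phi_m(k)|\le C\e^{-cm|k|^2}$ on a neighborhood of~$0$.
Moreover, for fixed~$k$,
\[
\Phi_m(k/\sqrt m)\,\e^{-\ii\sqrt m\,k\cdot\nabla\psi(p')}\to A(p)\e^{-k\cdot\Sigma k/2}.
\]
Now let $k$ range over a compact set disjoint from~$\Lambda$.
By Proposition~\ref{prop:renewal}, $\hat\rho(z,\ii k)\ne1$ for $|z|\le1$.
By compactness, $1-\hat\rho(z,p'-p+\ii k)$ is bounded away from $0$ on a slightly larger disc when $p'$ is close to~$p$.
Cauchy's formula applied to~\eqref{eq:gf} then gives $|\Phi_m(k)|\le C\e^{-cm}$.

In the lattice case, Fourier inversion on $[-\pi,\pi]^d$ shows that the mass of $\{Y=v\}$ is
\[
m^{-d/2}\Big(A(p)\,\mathfrak n\Big(\frac{v-m\nabla\psi(p')}{\sqrt m}\Big)+o(1)\Big),
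\]
uniformly in~$v$. We sum this against $F_{\theta'}$.

In the non-lattice case, let $f$ be a continuous integrable function on $\R$ whose Fourier transform has compact support.
Fourier inversion on $[-\pi,\pi]^{d-1}\times\R$ gives the statement with $\ind_{\{\bar x=0\}}f(w)$ in place of $F_{\theta'}$ and $\int f$ in place of~$\zeta(\theta)$.
For any $\vartheta>0$, the function $\e^{-\vartheta w}\ind_{\{w\ge0\}}$ lies between two such functions whose integrals are arbitrarily close~\cite{GV}.
We apply this with $\vartheta=\theta\pm\vep$ and let $\vep\to0$.

The generating functions of the other two measures have the same denominator as~\eqref{eq:gf}, so the same proof applies to them.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{sct:proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $y\in\cR$.
By Lemma~\ref{lem:attained} and Proposition~\ref{prop:localized}, the supremum defining $I(y)$ is positive and is attained at a localized $p=(h,\theta)$.
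By Proposition~\ref{prop:analytic}, $y=\nabla\psi(p)$, and $\nabla\psi$ has an analytic local inverse $y'\mapsto p(y')$.
By convexity, $I(y')=p(y')\cdot y'-\psi(p(y'))$ near~$y$.
Hence $I$ is analytic near~$y$, with $\nabla I(y)=p$ and $\nabla^2I(y)=\Sigma^{-1}$.

Let $p_n=(h_n,\theta_n)=p(y_n)$.
On words of length $n$ ending at $x_n$, we have
\[
p_n\cdot Y(\gamma)-n\psi(p_n)=nI(y_n)+\theta_n(w_1+\dots+w_n-t_n).
\]
By Lemma~\ref{lem:many}, it follows that
\begin{equation}\label{eq:conditional}
\P\big(\pi^{x_n}\in\mathrm{d}\gamma,\ G(x_n)\ge t_n\big)=\e^{-nI(y_n)}\,\ind_{\{|\gamma|=n\}}F_{\theta_n}(Y(\gamma)-ny_n)\,\mu_{p_n}(\mathrm{d}\gamma).
\end{equation}
We integrate and apply Proposition~\ref{prop:llt} with $v=ny_n=n\nabla\psi(p_n)$.
This gives the equivalent, with
\begin{equation}\label{eq:constant}
C^*(y)=\zeta(\theta)\sqrt{\frac{\det\nabla^2I(y)}{(2\pi)^d}}\ \lim_{\ell\to\infty}\e^{-\ell\psi(p)}\sum_{|x|=\ell}\E\big[\e^{h\cdot\bar x+\theta G(x)}\big],\qquad p=(h,\theta)=\nabla I(y).
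\end{equation}
The limit equals $A(p)$, so $C^*$ is positive and analytic.
\end{proof}

\section{Application: the conditioned geodesic}\label{sct:application}

\begin{proof}[Proof of Theorem~\ref{th:bridge}]
We keep the notation of Section~\ref{sct:proof}, and primes refer to the tilt $p'=p_n$.
By~\eqref{eq:conditional} and Theorem~\ref{th:main}, the conditional law of $\pi^{x_n}$ is at most $Cn^{d/2}\mu_{p_n}$.
We may therefore discard any set of words of length $n$ with $\mu_{p_n}$-mass $o(n^{-d/2})$.

(i) We discard the term $\rho'_0$ in~\eqref{eq:renewal}, whose mass at length $n$ is exponentially small.
The other terms lift the conditional law to a measure on sequences of blocks.
By the exponential moments, we may assume that every block has length at most $\log^2n$.
By~\eqref{eq:mass} and the exponential tails of $\e^{\theta_nw}\nu(\mathrm{d}w)$, we may also assume that $|w_k|\le\log^2n$ for all~$k$.
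Then $W_n$ varies by $o(1)$ within each block, and it suffices to observe it at the junctions between blocks.

Let $\mathbb Q_n$ be the law of an infinite sequence of independent blocks, the first with law proportional to $\rho'_{\mathrm L}$ and the others with law~$\rho'$.
By differentiating~\eqref{eq:tilt}, we see that $Y(\gamma)-|\gamma|y_n$ is centered under~$\rho'$, with covariance $\nabla^2\psi(p_n)\int|\gamma|\dd\rho'$.
The exponential moments are uniform in~$n$.
By Donsker's theorem for triangular arrays and the law of large numbers, $W_n$, observed at the junctions, converges under $\mathbb Q_n$ to a Brownian motion $W$ with covariance~$\Sigma$.

Fix $\lambda\in(1/2,1)$, and let $\tau$ be the first junction at or after time~$\lambda n$.
On $\{\tau\le\lambda n+\log^2n\}$, the conditional law of the blocks up to time $\tau$ has, with respect to $\mathbb Q_n$, a density proportional to
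\[
\int_{|\gamma'|=n-\tau}F_{\theta_n}\big(Y(\gamma[0,\tau])+Y(\gamma')-ny_n\big)\sum_j\big((\rho')^{*j}*\rho'_{\mathrm R}\big)(\mathrm{d}\gamma').
\]
By Proposition~\ref{prop:llt}, applied to this integral and to the normalizing constant, the density equals
\[
c_\lambda\,\mathfrak n\Big(\frac{W_n(\tau/n)}{\sqrt{1-\lambda}}\Big)+o(1),
\]
uniformly, for some constant $c_\lambda>0$.
So the conditional law of $W_n$ on $[0,\lambda]$ converges to the law of $W$ weighted by $c_\lambda\mathfrak n(W(\lambda)/\sqrt{1-\lambda})$.
This is a probability measure, hence it is the law on $[0,\lambda]$ of the Brownian bridge with covariance $\Sigma=(\nabla^2I(y))^{-1}$.

Reading the blocks in reverse order gives in the same way the convergence of $W_n(1)-W_n(1-\cdot)$ on $[0,\lambda]$ to a continuous process.
Thus $(W_n)$ is tight on $[0,1]$ and its limit points are continuous.
As $\lambda$ is arbitrary, (i) follows.

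(ii) If a geodesic is away from $\pi$ for more than $L$ consecutive steps, then some bypass on an interval $(i,j)$ with $j-i>L$ is as heavy as $\pi[i,j]$.
The strict inequalities~\eqref{eq:a} hold uniformly near~$p$.
So Lemma~\ref{lem:basic} applies to $p_n$, with constants independent of $n$ for $n$ large.

By Lemma~\ref{lem:basic}(i) and~\eqref{eq:mass}, the words of length $n$ that have a descending factor of length at least $L$ have mass at most $n^C\e^{-cL}$.
For any other word, Lemma~\ref{lem:basic}(ii) bounds the probability of such a bypass by $Cn^2\e^{-cL}$.
This event is increasing in the outer weights.
By Harris' inequality, the bound still holds conditionally on the word being the canonical geodesic.
Taking for $L$ a large multiple of $\log n$ completes the proof.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:attained}}\label{sct:appendix}

Let $m$ be large and $s=m^{-1/2}$.
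We first show that, uniformly in $|x|=m$,
\begin{equation}\label{eq:conc}
\log\E\big[\e^{s(G(x)-\E G(x))}\big]=o(sm).
\end{equation}
Let $\mathcal F_k$ be generated by the weights at levels $1,\dots,k$ in the box $[0,x]$, and let $M_k$ be the largest weight at level $k$ in this box.
Resample that level, and use primes for the resulting weights, passage time, and canonical geodesic.
Then
\[
\omega_{\pi'_k}-\omega'_{\pi'_k}\le G(x)-G'(x)\le\omega_{\pi_k}-\omega'_{\pi_k}.
\]
The site $\pi_k$ is independent of the new weights at level~$k$, and $\pi'_k$ is independent of the old ones.
So the martingale increment $D_k=\E[G(x)-G'(x)\mid\mathcal F_k]$ satisfies
\[
\sum_u\P(\pi'_k=u\mid\mathcal F_{k-1})\,\omega_u-\E[M_k]\le D_k\le M_k-\E[\omega].
\]
The function $\varphi(v)=\e^v-1-v$ is convex and non-negative.
By Jensen's inequality,
\[
\E[\e^{sD_k}\mid\mathcal F_{k-1}]=1+\E[\varphi(sD_k)\mid\mathcal F_{k-1}]\le1+\E\big[\varphi(s(\omega-\E M_k))\big]+\E\big[\varphi(s(M_k-\E\omega))\big].
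\]
Now $M_k$ is at least a copy of~$\omega$, and $\P(M_k>C\log m+v)\le C\e^{-cv}$ for $v\ge0$ by~\eqref{eq:A2}.
Also $\E[\varphi(2s\omega)]=o(s)$ by dominated convergence.
Hence both expectations are $o(s)+O(s^2\log^2m)=o(s)$, uniformly in~$k$.
This proves~\eqref{eq:conc}.

Let $y=(\xi,t)\in\cR$.
By concavity and homogeneity, there exists $h\in\R^{d-1}$ such that
\[
g(x)+h\cdot\bar x\le(g(\xi)+h\cdot\xi)|x|
\]
on $(0,\infty)^d$.
This extends to all $x\in\Z_+^d$, because $kg(x)+g(\ind)\le g(kx+\ind)$ for every~$k$, where $\ind=(1,\dots,1)$.
Since $\E[G(x)]\le g(x)$, the estimate~\eqref{eq:conc} gives
\[
\psi(sh,s)\le\frac1m\log Z_m(sh,s)\le s(g(\xi)+h\cdot\xi)+o(s).
\]
Thus $I(y)\ge s(t-g(\xi))-o(s)$, which is positive for $m$ large.

Finally, by~\eqref{eq:psibounds}, for any $p=(h,\theta)\in\cP$,
\[
p\cdot y-\psi(p)\le\big(\theta t-\log\E[\e^{\theta\omega}]\big)+(h\cdot\xi-h^*).
\]
The second term is at most $-c|h|$, because $\xi\in\Delta$.
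The first term tends to $0$ as $\theta\to0$.
It tends to $-\infty$ as $\theta\to\theta_\infty$, by~\eqref{eq:A2} and because $t<\omega_{\max}$.
As $I(y)>0$, the supremum can be restricted to a compact subset of~$\cP$, on which it is attained.
\qed

\end{document}
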